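\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Hyperbolic lattice point counting beyond Selberg's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{lattice points, pretrace formula, decoupling, Epstein zeta function}
\subjclass[2010]{Primary 11P21, 11N45, 11F72, 42B10}

\begin{abstract}
We count matrices in ${\rm SL}(n,\Z)$ of norm at most $T$. For $n=3,4$ and arbitrary base points we save a power of $T$ over the Selberg type error terms of Blomer and Lutsko. For $n\geq 4$ and almost all base points we determine the exact exponent of the error term.
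\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
By Poisson summation, a disc of radius $R$ contains $\pi R^2+O(R^{2/3})$ integer points. This argument bounds each non-zero frequency in absolute value, and it has been known since van der Corput that cancellation between the frequencies lowers the exponent. The hyperbolic counterpart of the exponent $2/3$ is Selberg's formula (see \cite[Section 12]{Iw})
$$\#\{\gamma\in{\rm SL}_2(\Z)\mid \|\gamma\|\leq T\}=6T^2+O(T^{4/3}),$$
where $\|g\|^2=\tr(g^\top g)$. Here the frequencies are not explicit, and savings are much harder to obtain. A power of $\log T$ is saved in \cite{CCLR} when the base points are Heegner points of different discriminants.

In this paper we pass the corresponding barrier in ranks $2$ and $3$. For $z,w\in{\rm SL}_n(\R)$ write
$$\mathcal N_n(T;z,w)=\#\{\gamma\in{\rm SL}_n(\Z)\mid\|z^{-1}\gamma w\|\leq T\}=c_nT^{n(n-1)}+E_n(T;z,w),$$
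where
$$c_n=\frac{\pi^{n^2/2}}{\Gamma(\frac{n^2-n+2}{2})\Gamma(\frac n2)\zeta(2)\cdots\zeta(n)}.$$

\begin{theorem}\label{thm1}
There is an absolute constant $\eta>0$ such that for all $T\geq1$ and all $z,w$ we have
$$E_3(T;z,w)\ll_{z,w}T^{5-\eta},\qquad E_4(T;z,w)\ll_{z,w}T^{54/5-\eta}.$$
\end{theorem}

The bound $E_n\ll T^{n(n-1)-\delta_n+\eps}$ was proved with $\delta_n=1/(n+1)$ by Duke--Rudnick--Sarnak \cite{DRS}, and with $\delta_n\sim 2/n$ by Gorodnik--Nevo--Yehoshua \cite{GNY}. Blomer and Lutsko \cite[Theorem 1]{BL} obtained
$$\delta_3=1,\qquad\delta_4=6/5,\qquad\delta_n=1+1/\sqrt2+O(1/n).$$
The first two values equal $2(n-1)/(n+1)$. As explained in \cite[Section 1.2]{BL}, this is the higher rank form of Selberg's exponent, namely the limit of estimating the spectral expansion term by term. Theorem \ref{thm1} gives $\delta_3>1$ and $\delta_4>6/5$.

Chatzakos, Dimakis and Katsivelos \cite{CDK} showed that $E_n(T;1,1)=\Omega(T^{n(n-1)-2})$, so the best conceivable result for all $z,w$ is $\delta_n=2$. We fall well short of this: our $\eta$ is very small, and we have not computed it. They also proved that $\delta_n=\min(n/2,2)$ is admissible for every $w$ and almost every $z$. In this setting we can give the final answer. Let $\Theta\in[1/2,1]$ be the supremum of the real parts of the zeros of the Riemann zeta function.

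\begin{theorem}\label{thm2}
Let $n\geq4$. For every $w$, almost every $z$ and all $\eps>0$ we have
$$E_n(T;z,w)\ll_{z,w,\eps}T^{n(n-2)+\Theta+\eps}.$$
For almost every pair $(z,w)$ the number $\Theta$ cannot be replaced by a smaller one.
\end{theorem}

Thus $\delta_n=n-1$ is admissible almost everywhere, and $\delta_n=n-1/2$ is admissible almost everywhere if and only if the Riemann hypothesis holds.

\subsection{The methods}
We factor $T=T_1T_2$ and write the critical part of the spectral sum as an integral $\int fv$ over ${\rm SL}_n(\Z)\backslash{\rm SL}_n(\R)$. Here $f$ is a wave of radius $T_1$ issuing from $z$, and $v$ is a wave of radius $T_2$ issuing from $w$. Locally $f$ is a sum of oscillating functions supported on thin slabs, one for each lattice point in the smaller ball. We choose $T_1$ so that a typical point lies on $M$ slabs, where $M$ is a small power of $T$. Up to small losses we then have
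$$\|f\|_2^2\ll M,\qquad\|v\|_2^2\ll M,\qquad\|v\|_1\ll1,$$
and the Cauchy--Schwarz inequality recovers the exponent of \cite{BL}. This can only be sharp if $f$ has size $M$ on a set of measure $1/M$. We show instead that, outside a harmless set, the fourth moment of $f$ is $O(M^2)$, as for a Gaussian.

The slabs are cut out by hyperplanes on the boundary of the cone of positive semidefinite matrices. Four of them correlate only where their normals are nearly dependent, and this happens in two ways:

a) Their intersection is nearly tangent to the cone. This is controlled by convexity; cf.\ Section \ref{fourth}.

b) The four lattice points are nearly coplanar. These points also lie near the boundary of the cone, and its curvature makes coplanar quadruples rare; cf.\ Section \ref{copl}.

For b) we use the decoupling theorem of Bourgain and Demeter \cite{BD}, who also introduced its application to additive energy, together with the iteration of Pramanik and Seeger \cite{PS}. Improving an $L^2$-bound by means of additive energy is in the spirit of Dyatlov and Zahl \cite{DZ}. The spectral estimates we start from are those of \cite{BL}.

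Theorem \ref{thm2} follows \cite{CD,CDK} in combining a maximal inequality with the Borel--Cantelli lemma. The new point is to separate the Epstein zeta functions from the rest of the spectrum and to evaluate their contribution.

\section{Preliminaries}

\subsection{Some notation}
Let $G={\rm SL}_n(\R)$, $\Gamma={\rm SL}_n(\Z)$, $K={\rm SO}(n)$, and
$$m=n-1,\qquad d=\dim G/K=\tfrac12n(n+1)-1.$$
The base points range over a fixed compact set, on which implied constants may depend. For $f:G\to\mathbb C$ we put
$$\KK_f(z,w)=\sum_{\gamma\in\Gamma}f(z^{-1}\gamma w),\qquad \mathcal R(f)u(h)=\int_Gf(g)u(hg)\,dg.$$
Let $\chi_T$ be the characteristic function of $\|g\|\leq T$. For symmetric matrices we write $\langle x,y\rangle=\tr(xy)$ and $x[\xi]=\xi^\top x\xi$. Spectral parameters $\mu\in\mathbb C^n$ have $\sum\mu_j=0$, are tempered if $\Re\mu=0$, and carry the maximum norm. For $\tau\in\mathfrak a^*=\{\tau\in\R^n\mid\sum\tau_j=0\}$ let $\gap(\tau)=\min_{i\neq j}|\tau_i-\tau_j|$ and
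$$\mathcal W(\tau)=\prod_{i<j}(1+|\tau_i-\tau_j|),\qquad
\mathcal G(\tau)=\sum_{t\in\{\min\tau_i,\,\max\tau_i\}}\ \prod_{j}(1+|t-\tau_j|)^{-1/2}.$$

\subsection{Spherical transform and pretrace formula}\label{spec}
For a smooth, compactly supported, bi-$K$-invariant $f$ with spherical transform $\tilde f$ we have
\begin{equation}\label{pre}
\KK_f(z,w)=\int\tilde f(\mu_\varpi)\varpi(z)\overline{\varpi(w)}\,d\varpi,
\end{equation}
where $\varpi$ runs over the spectrum of $\Gamma\backslash G/K$. By \cite[Lemma 1]{BL},
\begin{equation}\label{weyl}
\int_{\|\Im\mu_\varpi-\tau\|\leq1}|\varpi(z)|^2\,d\varpi\ll\mathcal W(\tau).
\end{equation}
By \cite[Lemma 3]{BL} and its proof we have, for large $\sigma$ and a constant $C_n$,
\begin{equation}\label{mellin}
\tilde\chi_T(\mu)=C_nT^{nm/2}\int_{(\sigma)}\frac{T^{nu}\prod_j\Gamma(\frac12(u-\mu_j))}{\Gamma(\frac12nu+\frac14nm+1)}\,du,
\end{equation}
and for $\mu$ in the spectrum with $\|\mu\|\leq T^{3/2}$,
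\begin{equation}\label{sph}
\tilde\chi_T(\mu)\ll T^{\frac12nm+n\|\Re\mu\|+\eps}\,\mathcal G(\Im\mu)\,(1+\|\mu\|)^{-\frac14nm-\frac12(1+\|\Re\mu\|)}.
\end{equation}
Moving the contour in \eqref{mellin} past the first pole, we see that the constant function contributes
\begin{equation}\label{const}
\vol\{\|g\|\leq T\}/\vol(\Gamma\backslash G)=c_nT^{nm}+O(T^{n(n-2)+\eps});
\end{equation}
the constant is computed in \cite[Appendix 1]{DRS}.

The spectrum is described in \cite[Section 2.5]{BL}, following \cite{MW}. A non-tempered parameter satisfies $\gap(\Im\mu)=0$, by unitarity. The partition $(n-1,1)$ with trivial inducing data gives the \emph{Epstein series}, with parameters
\begin{equation}\label{eps}
\mu(s)=\big(s+\tfrac{n-3}2,\,s+\tfrac{n-5}2,\ldots,\,s-\tfrac{n-1}2,\,m(\tfrac12-s)\big),\qquad\Re s=\tfrac12.
\end{equation}
All other non-constant components satisfy $\|\Re\mu\|\leq\max(\frac12,\frac{n-3}2)$. This uses the Jacquet--Shalika bound and the temperedness of cusp forms for ${\rm SL}_2(\Z)$.

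\subsection{Mean square bounds}
Put $b^*(g)=\overline{b(g^{-1})}$.

\begin{lemma}\label{l2}
Let $b$ be bounded, measurable, right $K$-invariant and supported in $\|g\|\leq T^2$, and let $B=b^**b$. Then
$$\int_{\Re\mu_\varpi=0}\tilde B(\mu_\varpi)|\varpi(w)|^2d\varpi\ll T^\eps\|b\|_2^2.$$
If $b$ is bi-$K$-invariant and supported in $\|g\|\leq2T$, then for $0\leq\beta\ll1$
$$\int_{\|\Re\mu_\varpi\|\leq\beta}|\tilde b(\mu_\varpi)|^2|\varpi(w)|^2d\varpi\ll T^{2n\beta+\eps}\|b\|_2^2.$$
\end{lemma}

\textbf{Proof.} We may assume that $b$ is smooth and $T$ is large. The function $\tilde B(i\tau)$ is non-negative. It is the Fourier transform of the Abel transform of $B$, which is supported in a ball of radius $O(\log T)$. Multiplying the latter by a smooth cutoff, we get for every $j$
\begin{equation}\label{band}
\tilde B(i\tau)\ll(\log T)^m\int\tilde B(i\tau')(1+\|\tau-\tau'\|)^{-j}d\tau'.
\end{equation}
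By \eqref{weyl} the first integral is therefore $\ll(\log T)^mI$, where $I=\int\tilde B(i\tau)\mathcal W(\tau)d\tau$. By \eqref{band} again, the region $\gap(\tau)\leq T^{-\eps}$ contributes $o(I)$ to $I$. Elsewhere $\mathcal W$ is at most $T^{O(\eps)}$ times the Plancherel density. The inversion formula gives $I\ll T^{O(\eps)}B(1)=T^{O(\eps)}\|b\|_2^2$.

In the second case the Abel transform of $b$ is supported on diagonal matrices $a$ with $\|a\|\leq2T$, and there $|a^{-\mu}|\ll T^{n\|\Re\mu\|}$. The same argument bounds $|\tilde b(\mu)|^2$ by $T^{2n\beta+\eps}$ times the integral in \eqref{band} at $\tau=\Im\mu$, and we conclude as before. \qed

\subsection{Smoothing}\label{smooth}
From here until the end of Subsection \ref{concl} we take $n\in\{3,4\}$ and $T$ large. We use three small absolute constants $c_0$, $\omega$, $\eta$. They are chosen in this order, each sufficiently small in terms of the previous ones. Put
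$$\Lambda=T^{\frac{2(n-1)}{n+1}},\quad r_0=T^{-c_0},\quad M=T^\omega,\quad L=T^{50\eta},\quad\delta=T^{9\eta}/\Lambda.$$
Then $T^{nm}=\Lambda^{d+1}$, and Theorem \ref{thm1} asserts that $E_n\ll\Lambda^dT^{-\eta}$. We write $U\lesssim V$ for $U\ll T^{O(\eta)}V$, where the constant in the exponent depends only on $n$. A function of $\mu$ is \emph{negligible} if it is $O(T^{-j}(1+\|\mu\|)^{-j})$ for every $j$.

Fix an even function $\psi_0\geq0$ in $C_c^\infty((-1,1))$ with integral $1$, and let
$$k_\lambda(g)=\int_{\lambda(\|g\|^2/T^2-1)}^\infty\psi_0(s)\,ds\qquad(2\leq\lambda\leq T^2).$$
This is an average of functions $\chi_{T'}$ with $T'=T(1+O(1/\lambda))$. Its left invariant derivatives of order $j$ are $O(\lambda^j)$. Applying powers of the Casimir operator, we see that $\tilde k_\lambda(\mu)$ is negligible for $\|\mu\|\gg\lambda T^\eta$. Define $F$ and $\Phi$ by
$$F(g)=k_{\Lambda T^\eta}(g)-k_{1/\delta}(g)=\Phi(\|g\|^2/T^2-1).$$
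The function $\Phi$ is smooth, odd and supported in $[-\delta,\delta]$, with $|\Phi|\leq1$ and $\Phi'\ll\Lambda T^\eta$.

Next fix a Weyl group invariant Schwartz function $\psi_1$ on $\mathfrak a^*$ with integral $1$ and compactly supported Fourier transform. Let $\mathcal M$ be the set of $\tau$ with $\|\tau\|\leq2\Lambda T^{2\eta}$ and $\gap(\tau)\geq\Lambda T^{-8\eta}$. By the Paley--Wiener theorem \cite[Chapter IV, Theorem 7.1]{He} there is a smooth bi-$K$-invariant function $\kappa$, supported within $O(\delta)$ of $K$, with
$$\tilde\kappa(i\tau)=\delta^m\int_{\mathcal M}\psi_1(\delta(\tau-\tau'))\,d\tau'.$$
The inversion formula gives $\|\kappa\|_\infty\lesssim\Lambda^d$, so $\|\kappa\|_1\lesssim1$. On the spectrum $\tilde\kappa$ is bounded. It is negligible if $\gap(\Im\mu)\leq\frac12\Lambda T^{-8\eta}$, in particular on the non-tempered spectrum, and also if $\|\mu\|\geq3\Lambda T^{2\eta}$. Moreover $1-\tilde\kappa$ is negligible if $\|\mu\|\leq\Lambda T^{2\eta}$ and $\gap(\Im\mu)\geq2\Lambda T^{-8\eta}$.

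\begin{cor}\label{neutral}
Let $u=\KK_\kappa(\cdot,w)$. If $b$ is bounded, measurable and supported in $\|g\|\leq T^2$, then
$$\|\mathcal R(b)u\|_2\ll T^\eps\|b\|_2,\qquad\KK_{\kappa*b*\kappa}(z,w)\ll\Lambda^{d/2}T^{10\eta}\|b\|_2.$$
\end{cor}

\textbf{Proof.} We may average $b$ over $K$ on the right. Then
$$\|\mathcal R(b)u\|_2^2=\int\tilde B(\mu_\varpi)|\tilde\kappa(\mu_\varpi)|^2|\varpi(w)|^2d\varpi.$$
The non-tempered part is negligible, as $|\tilde B|\leq\|b\|_1^2$, and Lemma \ref{l2} bounds the rest. Unfolding gives $\KK_{\kappa*b*\kappa}(z,w)=\int_{\Gamma\backslash G}\KK_\kappa(z,h)\mathcal R(b)u(h)\,dh$. Finally $\|\KK_\kappa(z,\cdot)\|_2^2\ll(\Lambda T^{2\eta})^d$ by \eqref{weyl}, and $d\leq 9$. \qed

\section{Spacing of lattice points}

Write $T=T_1T_2$, where $Z:=T_1^{nm}=\Lambda M$. Every $g\in G$ has a unique decomposition
\begin{equation}\label{qr}
g=k\begin{pmatrix}T_1A^{1/2}&T_1A^{1/2}\xi\\0&T_1^{-m}(\det A)^{-1/2}\end{pmatrix}
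\end{equation}
with $k\in K$, a positive definite $m\times m$ matrix $A=A(g)$ and $\xi=\xi(g)\in\R^m$. Haar measure is $Z\,dk\,dA\,d\xi$, up to a constant and a power of $\det A$. We put
\begin{equation}\label{x}
x(g)=\frac{g^\top g}{T_1^2}=\begin{pmatrix}A&A\xi\\\xi^\top A&A[\xi]+Z^{-2/m}/\det A\end{pmatrix}.
\end{equation}
Let $\mathcal D$ be the set of $g$ such that the eigenvalues of $A$ lie in $[1/(2L),2]$ and $|\xi|\leq1/5$. Near $\mathcal D$ the pair $(A,\xi)$ is a Lipschitz function of $x$, with constant $\lesssim1$. For $h\in\Gamma\backslash G$ let $X_h=z^{-1}\Gamma h\cap\mathcal D$. We consider three properties of a finite set $X\subseteq\mathcal D$.

\begin{itemize}
\item[(S1)] The vectors $\xi$ are $Z^{-1/m}$-separated. In particular $|X|\ll Z$.
\item[(S2)] For $\varrho,t\leq1$, each box $|\xi-\xi_0|\leq\varrho$, $\|A-A_0\|\leq t$ contains $\lesssim M^2(1+Z(\varrho t)^m)$ points.
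\item[(S3)] For $r\geq r_0$, each ball of radius $r$ in the coordinates $(A,\xi)$ contains $\lesssim Zr^d$ points.
\end{itemize}

\begin{lemma}\label{space}
{\rm a)} Every $X_h$ is a disjoint union of $\lesssim1$ sets satisfying {\rm(S1)}.

{\rm b)} There is a set $\mathcal B\subseteq\mathcal D$ of volume $\lesssim Z/M^2$ such that $X_h\setminus\mathcal B$ satisfies {\rm(S2)} for every $h$.

{\rm c)} $X_h$ satisfies {\rm(S3)} for all $h$ outside a set of measure $O(r_0)$.
\end{lemma}

\textbf{Proof.} As in the study of pair correlations (cf.\ \cite{KK}), we sort pairs $g,g'\in X_h$ by $\nu=g'g^{-1}\in z^{-1}\Gamma z$. By \eqref{qr},
\begin{equation}\label{nu}
\nu=k'\begin{pmatrix}B&v\\0&1/\det B\end{pmatrix}k^{-1},\quad B=A'^{1/2}A^{-1/2},\quad v=Z^{1/m}(\det A)^{1/2}A'^{1/2}(\xi'-\xi).
\end{equation}

a) If $|\xi-\xi'|\leq Z^{-1/m}$, then $\|\nu\|\lesssim1$, which leaves $\lesssim1$ choices for $\nu$. So the graph joining such pairs has degree $\lesssim1$, and we colour it greedily.

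b) For dyadic $1\leq s\leq Z$ and $1/T\leq t\leq4$, let $N_{s,t}(g)$ count the $\nu\in z^{-1}\Gamma z$ for which $g'=\nu g$ lies in $\mathcal D$ and satisfies $s\leq Z^{1/m}|\xi'-\xi|\leq2s$ and $\|A'-A\|\leq t$. We claim that for fixed $(A,\xi)$ the average of $N_{s,t}(g)$ over $k$ in \eqref{qr} is $\lesssim(st)^m$.

By \eqref{nu}, the singular values of $\nu$ are $s,1,\ldots,1,1/s$ up to factors $T^{O(\eta)}$. A unit neighbourhood of the set of such matrices has volume $\lesssim s^{2m}$, so $\lesssim s^{2m}$ elements $\nu$ occur. Fix one, and put $Q=\nu^\top\nu-1$ and $u=ke_n$. Since $\|B^\top B-1\|\lesssim t$, there is a vector $q$ with
$$\|Q-uq^\top-qu^\top\|\lesssim t,\qquad|u\wedge q|=|B^\top v|\gtrsim s.$$
Let $u'$ be another unit vector arising from the same $\nu$. The form $Q$ is $\lesssim t$ on $u'^\perp$, and hence $|u\wedge u'|\,|q\wedge u'|\lesssim t$. On the other hand $|u\wedge q|\leq|q|\,|u\wedge u'|+|q\wedge u'|$. So $u'$ makes an angle $\lesssim t/s$ with $\pm u$ or with $\pm q$. The admissible $k$ therefore have measure $\lesssim(t/s)^m$, which proves the claim.

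Let $\mathcal B$ be the set of $g$ with $N_{s,t}(g)>M^2(st)^m$ for some $s,t$. Its volume is $\lesssim Z/M^2$ by Markov's inequality. If a box contains a point $g\notin\mathcal B$, we sum $N_{s,t}(g)$ over $s\ll\varrho Z^{1/m}$ and use a) for the closest neighbours. This gives (S2); the case $t<1/T$ follows from $t=1/T$, as $Z\leq T^m$.

c) It suffices to treat $O(r_0^{-d})$ balls of radius $r_0$. Given one of them, let $E\subseteq G$ correspond to the concentric ball of radius $L^3r_0$. Then $Zr_0^d\lesssim\vol E\lesssim Zr_0^d$. Let $\psi$ be the $L^1$-normalized characteristic function of the $r_0$-neighbourhood of $K$, and $\psi_z=\KK_\psi(z,\cdot)$, so that $\|\psi_z\|_2^2\ll r_0^{-d}$. The number of points in the ball is at most
$$\KK_{\psi*1_E}(z,h)=\int_E\psi_z(hg^{-1})\,dg,$$
whose mean over $h$ is $O(\vol E)$. Matrix coefficients of $K$-fixed unit vectors orthogonal to the constants are $O(\|g\|^{-c})$ for some $c>0$ \cite{Oh}. So the variance is
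$$\ll r_0^{-d}\int_E\int_E\|g'g^{-1}\|^{-c}\,dg\,dg'\ll r_0^{-d}(\vol E)^{2-c'}$$
for some $c'>0$, because the pairs with $\|g'g^{-1}\|^{nm}\leq(\vol E)^{1/2}$ have measure $O((\vol E)^{3/2})$. Since $Z\geq T$, Chebyshev's inequality completes the proof if $c_0$ is small enough. \qed

\section{Coplanar quadruples}\label{copl}

In this section and the next, $X$ satisfies (S1), and we identify $g\in X$ with the symmetric matrix $x(g)$. Let $e(x_1,\ldots,x_j)$ be the distance from the vector $(x_j,1)$ to the span of the $(x_i,1)$, $i<j$. We call a tuple \emph{$\alpha$-separated} if its vectors $\xi$ are, and we always assume $r_0\leq\alpha\leq1$. Put $\alpha_*=c\alpha^2/L$ with a small constant $c>0$.

\begin{lemma}\label{convex}
Let $x_1,\ldots,x_j$ be $\alpha$-separated, $j\in\{3,4\}$. Suppose that $|\sum\beta_i(x_i,1)|\leq\alpha_*$ with $\max|\beta_i|=1$. Then two of the $\beta_i$ are $\geq\alpha_*$ and two are $\leq-\alpha_*$. In particular, $\alpha$-separated triples have $e\geq\alpha_*$.
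\end{lemma}

\textbf{Proof.} Let $u_l=(-\xi_l,1)$. By \eqref{x} we have $\alpha^2/L\ll x_i[u_l]\ll1$ for $i\neq l$, while $x_l[u_l]\lesssim Z^{-2/m}$. Suppose that $\beta_1=1$. Evaluating the relation at $u_l$ with $l\neq1$ shows that $\beta_i\leq-\alpha_*$ for some $i\neq l$. Repeating this with $l=i$ gives a second such index. Since $|\sum\beta_i|\leq\alpha_*$, some coefficient is $\leq-1/4$, and the same argument applies with the signs reversed. \qed

\begin{lemma}\label{energy}
Suppose that $X$ satisfies {\rm(S1)} and {\rm(S2)}. The number of $\alpha$-separated quadruples with $e\leq t$ is
$$\ll(M/\alpha)^{O(1)}Z^4\big(t^{11/6}+Z^{-14/13}\big).$$
\end{lemma}

\textbf{Proof.} It suffices to prove the bound $(M/\alpha)^{O(1)}Z^4R^{-(m+2)/2+1/6}$ for $t=1/R$, under the assumption
$$P:=ZR^{-m/2}\geq R^{2/3}.$$
Indeed, the largest admissible $R$ gives $Z^{-11/10}$ for $m=2$ and $Z^{-14/13}$ for $m=3$. We may also assume $1/R\leq\alpha_*/2$, since otherwise the bound is trivial.

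For a positive measure $\lambda$ on ${\rm Sym}_n(\R)\times\R$, let $\mathcal E(\lambda)$ be the $\lambda^{\otimes4}$-measure of the set $|\zeta_1+\zeta_2-\zeta_3-\zeta_4|\leq1/R$. This is monotone in $\lambda$, and it changes by a bounded factor if $1/R$ does. Hence $\mathcal E(\lambda)\asymp\|\hat\lambda(R\,\cdot)\psi\|_4^4$ for a fixed $\psi$ whose Fourier transform is a non-negative bump function. Let $\lambda_X$ be the sum over $x\in X$ of the images of Lebesgue measure under
$$[\alpha_*/2,2]\ni\beta\mapsto\beta(x,1).$$
By Lemma \ref{convex}, each quadruple to be counted contributes $\gg R^{-3}$ to $\mathcal E(\lambda_X)$ after reordering: we may dilate its relation and perturb each coefficient by $O(1/R)$. So the count is $\ll R^3\mathcal E(\lambda_X)$.

\emph{Step 1: decoupling.} We use \cite[Theorem 1.1]{BD} with $p=4$. If $f$ has Fourier support in the $\delta_0$-neighbourhood of the unit paraboloid in $\R^{m+1}$, $m\geq2$, then
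$$\|f\|_4\ll\delta_0^{-(m-2)/8-\eps}\Big(\sum\|f_\vartheta\|_4^2\Big)^{1/2},$$
where $\vartheta$ runs over caps of diameter $\delta_0^{1/2}$. By Fubini's theorem the same holds for cylinders over the paraboloid.

Put $D=L/\alpha_*$ and $\sigma=R^{-\eps}$. At the cost of a factor $R^{O(\eps)}$, we restrict $\lambda_X$ to the pairs $(x,\beta)$ with $\|\beta A-A_0\|\leq\sigma$. Here $A_0$ is one of the values of $\beta A$, so $\|A_0^{-1}\|\ll D$. Let $\lambda$ be a further restriction on which $\xi$ lies in a ball of radius $r\geq R^{-1/2}$, and put $r'=\max(\sigma^{1/2}r,R^{-1/2})$. After a shear $x\mapsto u^\top xu$, which preserves $A$, the ball is centred at $0$. As $Z^{-2/m}L^m\ll1/R$, the last column $(b,c)$ of $\beta x$ then satisfies
$$b\ll r,\qquad c=A_0^{-1}[b]+O(Dr'^2),\qquad\xi=A_0^{-1}b+O(Dr').$$
Thus the $O(1/R)$-neighbourhood of the support of $\lambda$ lies within $O(Dr'^2)$ of a cylinder over a paraboloid. We rescale and decouple $\lambda$ into the $O((r/r')^m)$ pieces on which $b$ lies in a cube of side $r'$. We split each of these into $D^{O(1)}$ pieces $\lambda'$ on which $\xi$ lies in a ball of radius $r'$. This gives
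$$\mathcal E(\lambda)\ll D^{O(1)}(r/r')^{3m-2+\eps}\max\mathcal E(\lambda').$$
After $O(1/\eps)$ steps we reach $r=R^{-1/2}$. Fixing $\eps$ small enough, we obtain
\begin{equation}\label{dec}
\mathcal E(\lambda_X)\ll D^{O(1)}R^{(3m-2)/2+1/6}\max\mathcal E(\lambda_{X'}),
\end{equation}
where $X'\subseteq X$ runs over the subsets with $\xi$ in a ball of radius $R^{-1/2}$.

\emph{Step 2: one piece.} By (S1) we have $|X'|\ll P$. By (S2), a box with radii $sR^{-1/2}$ in $\xi$ and $t$ in $A$, where $s,t\leq1$, contains $\lesssim M^2(1+P(st)^2)$ points. In particular, a ball of radius $t$ contains $\lesssim M^2(1+Pt^2)$ points of $X'$.

We claim that for $1/R\leq v\ll1$, the $v$-neighbourhood of a segment joining two points of $X'$ contains $\lesssim M^2Pv^{1/2}$ points of $X'$. Parametrize the segment by $[0,1]$. Along it, $A$ moves with speed $O(1)$ and $\xi$ with speed $\lesssim R^{-1/2}$. Cut it into pieces of parameter length $t$. If $v\geq1/P$, we take $t=\max(v,P^{-1/2})$ and $s=1$, and find $\lesssim M^2(P^{1/2}+Pv)$ points. If $v<1/P$, we take $s=t=P^{-1/4}$, which is permitted since $v\leq tR^{-1/2}$. We find $\lesssim M^2P^{1/4}\leq M^2PR^{-1/2}$ points. The claim follows in both cases.

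Given a quadruple in $X'$, let $d_1$ be its diameter and $d_2$ its largest distance from a segment realizing the diameter. Replace either number by $1/R$ if it is smaller. The quadruple contributes $\ll R^{-3}/(d_1d_2)$ to $\mathcal E(\lambda_{X'})$, as one sees from the three largest singular values of the matrix with columns $(x_i,1)$. There are $\lesssim M^6P$ quadruples with $d_1\leq P^{-1/2}$, and for these $1/(d_1d_2)\leq R^2\leq P^3$. For the others, the sum of $1/d_1$ over the endpoints of the segment is $\lesssim M^2P^2$. By the claim, the sum of $1/d_2$ over the remaining two points is $\lesssim M^4P^2$. Hence $\mathcal E(\lambda_{X'})\lesssim M^6R^{-3}P^4$, and \eqref{dec} gives the lemma. \qed

\section{A fourth moment estimate}\label{fourth}

Let $\mathcal Y\subseteq{\rm Sym}_m(\R)\times\R^m\cong\R^d$ be a small fixed ball about $(1,0)$. We identify $y=(S,p)\in\mathcal Y$ with the singular matrix $[1\ p]^\top S[1\ p]$ and put
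$$\ell_x(y)=\langle x,y\rangle-1=\tr(Sx^p)-1,\qquad x^p=[1\ p]\,x\,[1\ p]^\top.$$
If $(x_*,x_{nn})$ is the last column of $x$, then
\begin{equation}\label{grad}
\nabla_S\ell_x=x^p,\qquad\nabla_p\ell_x=2S(x_*+x_{nn}p),\qquad\nabla_p^2\ell_x=2x_{nn}S.
\end{equation}
For a tuple $x_1,\ldots,x_j$ write $\ell_i=\ell_{x_i}$ and
$$J=|\nabla\ell_1\wedge\cdots\wedge\nabla\ell_j|,\qquad J^\flat=|\nabla_S\ell_1\wedge\cdots\wedge\nabla_S\ell_j|.$$
Let $\delta\leq\varrho\leq r_0$. The tuple is \emph{incident} with $y$ if $|\ell_i(y)|\leq\varrho$ for all $i$. Note that $J^\flat(x)\gg1$ if $x$ is incident with $y$.

\begin{lemma}\label{slab}
Let $j\leq4$ and $r,\theta\leq1$. Let $\Sigma$ be the set of points incident with $x_1,\ldots,x_j$ in a ball of radius $r$. Then
\begin{align}
\meas\{y\in\Sigma\mid J\geq\theta\}&\ll\theta^{-1}\varrho^jr^{d-j},\label{sa}\\
\meas\{y\in\Sigma\mid J^\flat(x_1,\ldots,x_{j-1})\geq\theta\}&\ll\frac{\theta^{-O(1)}\varrho^jr^{d-j-1}}{\max(e(x_1,\ldots,x_j),\varrho)}\quad(j\geq2).\label{sb}
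\end{align}
\end{lemma}

\textbf{Proof.} For \eqref{sa}, some $j\times j$ minor of the gradients is $\gg\theta$. We replace the corresponding coordinates by $\ell_1,\ldots,\ell_j$. This map has bounded multiplicity by B\'ezout's theorem.

For \eqref{sb}, let $C$ be a large constant. We may assume that $\theta$ is small and, at the cost of a factor $\theta^{-O(1)}$, that the set lies within $\min(r,\theta^C)$ of one of its points $y_0=(S_0,p_0)$. There are $j-1$ entries $S''$ of $S$ for which the minor of $(\nabla_S\ell_i)_{i<j}$ is $\gg\theta$ near $y_0$. The $\ell_i$ are affine in $S$, so we can use $\ell_1,\ldots,\ell_{j-1}$ as coordinates in place of $S''$, together with the other entries $S'$ and $p$. This gives the bound $\theta^{-1}\varrho^{j-1}r^{d-j+1}$, which suffices if $e\leq\theta^{-C}\varrho$. Assume now that $e>\theta^{-C}\varrho$.

Choose $\beta_i\ll\theta^{-1}$ such that for $x=x_j-\sum_{i<j}\beta_ix_i$ the derivatives of $\ell_x$ with respect to $S''$ vanish at $y_0$. Since $\langle x,y_0\rangle=1-\sum\beta_i+O(\varrho/\theta)$, we have $e\ll\|x\|+\varrho/\theta$, and so $\|x\|\gg e$. Fix the values of $\ell_1,\ldots,\ell_{j-1}$, and regard $\ell_x$ as a function of $(S',p)$. It differs from $\ell_j$ by a constant, and its derivatives of order $1$, $2$ and $3$ are $\ll\theta^{-O(1)}\|x\|$.

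By \eqref{grad}, its gradient at $y_0$ has size $\asymp g:=\|x^{p_0}\|+|x_*+x_{nn}p_0|$, and its Hessian in $p$ is $2x_{nn}S_0+O(g/\theta)$. Moreover $\|x\|\asymp g+|x_{nn}|$. So either the gradient is $\gg\theta\|x\|$, or the Hessian in $p$ is definite with eigenvalues of size $\|x\|$. For large $C$ the same alternative holds throughout our neighbourhood of $y_0$.

In the first case $|\ell_j|\leq\varrho$ on a set of measure $\ll\varrho r^{d-j}/(\theta\|x\|)$. In the second case we fix all variables except two coordinates of $p$. A function on a convex planar set with Hessian $\geq H$ stays in an interval of length $2\varrho$ on a set of area $O(\varrho/H)$; this follows by using polar coordinates about its minimum. So the measure is $\ll\varrho r^{d-j-1}/\|x\|$. Integrating over $\ell_1,\ldots,\ell_{j-1}$ gives \eqref{sb}. \qed

\medskip

For a condition $\mathcal C$, let $I_j(\mathcal C)$ be the integral over $y\in\mathcal Y$ of the number of $j$-tuples of distinct points of $X$ that are incident with $y$ and satisfy $\mathcal C$. We have $e(x_1,x_2)\gtrsim|\xi_1-\xi_2|$. Hence \eqref{sb} with $r=1$ and (S1) give
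\begin{equation}\label{pairs}
I_2(|\xi_1-\xi_2|\leq t)\lesssim|X|Z\varrho^2t\qquad(t\leq1).
\end{equation}

\begin{cor}\label{count}
Suppose that $X$ satisfies {\rm(S3)}. For $2\leq j\leq4$ and $r_0\leq t\ll1$ we have
\begin{align}
I_j(t/2\leq J\leq t)&\lesssim(Z\varrho)^jt,\label{c1}\\
I_j(J\geq\theta,\ J^\flat\leq t)&\lesssim\theta^{-1}(Z\varrho)^jt\qquad(j\leq3),\label{c2}\\
I_j(J^\flat(x_1,\ldots,x_{j-1})\geq\theta,\ e\geq\theta,\ J\leq t)&\lesssim\theta^{-O(1)}(Z\varrho)^jt.\label{c3}
\end{align}
\end{cor}

\textbf{Proof.} Cover $\mathcal Y$ by $O(t^{-d})$ balls of radius $t$, and let $y=(S,p)$ be one of the centres. Up to an error $\lesssim Z^{-2/m}$, we have
$$\nabla\ell_x(y)=\Big(A',\frac{2SA'\xi}{1+p\cdot\xi}\Big),\qquad A'=(1+p\xi^\top)A(1+\xi p^\top).$$
This determines $(A,\xi)$ with Lipschitz constant $\lesssim1$. By (S3), each cube of side $t$ in $\R^d$ contains $\lesssim Zt^d$ of these gradients.

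If $x$ is incident with a point of the ball, then $\nabla\ell_x(y)$ lies within $O(t)$ of the affine hyperplane $\tr(SA')=1$. Among bounded $j$-tuples of such vectors, those with wedge product $O(t)$ have volume $\ll t^jt^{d-j+1}$. Indeed, the wedge product is the product of the distances of the $i$-th vector from the span of its predecessors. The first distance is $\asymp1$, and for $i\geq2$ the distance is at most $s$ on a set of volume $\ll ts^{d-i+1}$.

So $\lesssim(Zt)^jt^{d-j+1}$ tuples are incident with a point of the ball at which $J\leq t$. In the same way, $\lesssim(Zt)^jt^{d-m-j+1}$ tuples are incident with a point at which $J^\flat\leq t$. We multiply by the number of balls and by the bounds of Lemma \ref{slab} with $r=t$. The resulting powers of $t$ are $d-j$, $d-m-j+1$ and $d-j$, and each is at least $1$. \qed

\medskip

Put $\Xi(t)=\min(t^4/M^2,t^2)$.

\begin{lemma}\label{main}
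Let $f(y)=\sum_{x\in X}a_x(y)\Phi(\ell_x(y))$, where the $a_x$ are real, bounded by $1$, and Lipschitz with constant $\lesssim1$. If $X$ satisfies {\rm(S1)}, then $\int_{\mathcal Y}f^2\lesssim M^2|X|/Z$. If it also satisfies {\rm(S2)} and {\rm(S3)}, then
$$\int_{\mathcal Y}\Xi(f(y))\,dy\lesssim1.$$
\end{lemma}

\textbf{Proof.} Since $Z\delta\lesssim M$, the first bound follows from \eqref{sa} with $j=1$ and from \eqref{pairs}, with $\varrho=\delta$.

\emph{Step 1: degenerate configurations are rare.} Take $\varrho=CM^6\delta$ with a large constant $C$, so that $Z\varrho\ll M^{O(1)}$. Let $\alpha_1$ be a small fixed negative power of $T$, and let $\alpha_{i+1}=\alpha_i^{C}$. Consider the following conditions on tuples of distinct points incident with $y$:
\begin{align*}
&\text{pairs:}&&(1)\ |\xi_1-\xi_2|>\alpha_1,&&(2)\ J>\alpha_2,&&(3)\ J^\flat>\alpha_3;\\
&\text{triples:}&&(4)\ J>\alpha_4,&&(5)\ J^\flat>\alpha_5;\\
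&\text{quadruples:}&&(6)\ e>\alpha_6,&&(7)\ J>\alpha_7.
\end{align*}
Let $N_i(y)$ count the tuples that violate $(i)$, although all their subtuples, in any order, satisfy the earlier conditions. We claim that
\begin{equation}\label{rare}
\int_{\mathcal Y}N_i\ll M^{O(1)}\alpha_1\qquad(1\leq i\leq7).
\end{equation}
For $i=1$ this is \eqref{pairs}. For $i=3,5$ we use \eqref{c2}, and for $i=2,4,7$ we use \eqref{c3}, together with Lemma \ref{convex} if $i=4$. In these five cases the bound is $M^{O(1)}\alpha_{i-1}^{-O(1)}\alpha_i$. For $i=6$ we use \eqref{sb} with $r=1$, and we sum dyadically over $e$ by Lemma \ref{energy}. As $\varrho\geq1/Z$, this gives
$$\int_{\mathcal Y}N_6\ll(M/\alpha_5)^{O(1)}\big(\alpha_6^{5/6}+Z^{-1/13}\big).$$
Thus \eqref{rare} holds if we first fix $C$ large and then fix the exponent of $\alpha_1$ sufficiently small; in particular we arrange $\alpha_7\geq2r_0$. These choices do not depend on $\omega$ or $\eta$.

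Let $\mathcal S$ consist of the boundary of $\mathcal Y$ and of all $y$ for which three or four distinct points of $X$ have $|\ell_i(y)|\leq\delta$ and $J\leq\alpha_7/2$. Put
$$q(y)=\min\big(1,\ {\rm dist}(y,\mathcal S)/(M^6\delta)\big),\qquad\mathcal S'=\{y\in\mathcal Y\mid q(y)<1\}.$$
Away from the boundary, every point of $\mathcal S'$ is incident with a tuple violating (4) or (7), so that some $N_i$ is positive there. Hence $\meas\mathcal S'\ll M^{O(1)}\alpha_1$.

Let $N(y)$ be the number of points incident with $y$, so $|f|\leq N$. Let $N'(y)$ be the number of incident triples all of whose pairs satisfy (1)--(3). By \eqref{rare} for $i=4$ and by \eqref{c1}, we have $\int N'\ll M^{O(1)}$. If $N\geq10$ and $N_1+N_2+N_3\leq N^2/10$, then $N'\gg N^3$. So in all cases
$$N^2\ll1+N_1+N_2+N_3+N'^{2/3}.$$
H\"older's inequality now gives
\begin{equation}\label{bad}
\int_{\mathcal S'}f^2\ll M^{O(1)}\alpha_1^{1/3}\ll1
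\end{equation}
if $\omega$ is small enough.

\emph{Step 2: cancellation.} In view of \eqref{bad}, it remains to show that $\int qf^4\lesssim M^2$. From now on take $\varrho=\delta$, and expand the fourth power. The terms with at most two distinct points contribute $\lesssim M^2$, as in the first part.

Consider a term with $j\in\{3,4\}$ distinct points $x_1,\ldots,x_j$, where $x_1$ occurs only once. Put $\theta=M^{-2}$, and use a Lipschitz partition of unity in $J/\theta$ to separate the ranges $J\leq2\theta$ and $J\geq\theta$. Where the integrand is non-zero we have $J>\alpha_7/2$. So by \eqref{c1} the first range contributes $\lesssim M^4\theta=M^2$ in total.

In the second range let $V$ be the vector field of least norm with $V\ell_1=1$ and $V\ell_i=0$ for $1<i\leq j$. Then $V\ll\theta^{-1}$ and $\nabla V\ll\theta^{-2}$. Since $\Phi$ is odd, it has a primitive $\Psi\ll\delta$ supported in $[-\delta,\delta]$. Let $U$ be the product of $q$, the amplitudes and the cutoff in $J$. It is Lipschitz with constant $\lesssim(M^6\delta)^{-1}$ and vanishes on the boundary. Let $\Pi$ be the product of the three remaining factors $\Phi(\ell_i)$, so that $V\Pi=0$. By \eqref{sa},
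$$\int\Phi(\ell_1)\,\Pi\,U\,dy=-\int\Psi(\ell_1)\,\Pi\,{\rm div}(UV)\,dy\lesssim\frac{1}{M^6\theta}\cdot\frac{\delta^j}{\theta}.$$
The sum over all $O(Z^j)$ terms is $\lesssim M^4M^{-6}\theta^{-2}=M^2$. \qed

\section{Lattice point count}

\subsection{Removing the walls}
The function $\mathcal N_n(T;z,w)$ is increasing in $T$. For Theorem \ref{thm1} it therefore suffices to show that
$$\KK_{k}(z,w)=c_nT^{nm}+O(\Lambda^dT^{-\eta}),\qquad k=k_{\Lambda T^\eta}.$$
We apply \eqref{pre} and write $\tilde k=(1-\tilde\kappa^2)\tilde k+\tilde\kappa^2\tilde k$. In the first term the constant function gives the main term with an acceptable error, by \eqref{const}. Up to a negligible error, the rest of this term comes from
$$\|\mu\|\leq R:=\Lambda T^{2\eta},\qquad\gap(\Im\mu)\leq2\Lambda T^{-8\eta}.$$
We estimate it by \eqref{weyl} and \eqref{sph}, as in \cite[Sections 4.2 and 4.3]{BL}. We have $\mathcal G\mathcal W\ll(1+\|\tau\|)^{m^2/2}$, and the exponent drops by $1/2$ if $\gap(\tau)=0$. Moreover $m^2/2-nm/4-1/2=n-3$ for $n=3,4$. So the tempered spectrum contributes
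$$\ll T^{nm/2+\eps}R^{n-3}\cdot R^{n-2}\Lambda T^{-8\eta}\ll\Lambda^dT^{-2\eta+\eps}.$$
The non-tempered spectrum with $\|\Re\mu\|\leq1/2$ contributes
$$\ll T^{nm/2+n/2+\eps}R^{n-3-\frac12-\frac14}\cdot R^{n-2}.$$
This is $\lesssim T^{19/4}$ for $n=3$ and $\lesssim T^{107/10}$ for $n=4$. There remain the Epstein series for $n=4$, which contribute $O(T^{10+\eps})$. All of these bounds are acceptable.

Since $\tilde\kappa^2\tilde k_{1/\delta}$ is negligible, we are left with proving
\begin{equation}\label{goal}
\KK_{\kappa*F*\kappa}(z,w)\ll\Lambda^dT^{-\eta}.
\end{equation}

\subsection{Factorization}
Let $W(A)\in[0,1]$ be a function of the smallest eigenvalue of $A$ that vanishes below $1/L$, equals $1$ above $2/L$, and is linear in between. Fix a non-zero smooth function $0\leq\varphi\leq1$ supported in $[-\frac1{10},\frac1{10}]$, not vanishing at $0$. In the coordinates \eqref{qr} put
$$f_1(g)=\Phi(\tr A-1)\,W(A)\,\varphi(|\xi|).$$
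Let $a={\rm diag}(T_2,\ldots,T_2,T_2^{-m})$. Let $\mathcal U$ be the ball of radius $1/(\Lambda L)$ about $1$ in the lower triangular subgroup of $G$, and let $b$ be the $L^1$-normalized characteristic function of $\mathcal UaK$. Conjugation by $a^{-1}$ expands this subgroup by the factor $T_2^{nm}=\Lambda^d/M$. So $\vol(\mathcal UaK)\asymp(\Lambda L)^{-d}T_2^{nm}$ and
\begin{equation}\label{b}
\|b\|_2^2\lesssim M.
\end{equation}

\begin{lemma}\label{factor}
For some constant $c>0$ we have $\|F-cT_2^{nm}f_1*b\|_2^2\ll\Lambda^dT^{9\eta}/L$.
\end{lemma}

\textbf{Proof.} Both functions are bi-$K$-invariant, so let $g={\rm diag}(T\sigma_1,\ldots,T\sigma_m,s)$ with decreasing positive entries, and put $\sigma={\rm diag}(\sigma_1,\ldots,\sigma_m)$. Haar measure in these coordinates is $\ll T^{nm}\sigma_m\,d\sigma$ for $\|g\|\ll T$. Hence the shell $\mathcal T=\{|\,\|g\|^2/T^2-1|\leq3\delta\}$ has volume $\ll T^{nm}\delta=\Lambda^dT^{9\eta}$. Its part with $\sigma_m^2\leq2/L$ has volume $\ll\Lambda^dT^{9\eta}/L$. It therefore suffices to show that
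\begin{equation}\label{approx}
cT_2^{nm}(f_1*b)(g)=F(g)W(\sigma^2)+O\big(T^\eta L^{-1}1_{\mathcal T}(g)\big).
\end{equation}

The value $(f_1*b)(g)$ is an average over $\upsilon\in\mathcal U$ of $\int_Kf_1(g_1\upsilon^{-1})\,dk$, where $g_1=gka^{-1}$. Let $\phi$ be the angle between $ke_n$ and $\pm e_n$. If the integrand is non-zero, then $g_1\in\mathcal D$ and
$$k^\top g^\top gk=T^2\big({\rm diag}(A(g_1),0)+O(T_2^{-n})\big),\qquad|gke_n|\ll TT_2^{-n}.$$
Since $T_2^n\geq\Lambda^2$, it follows that $g\in\mathcal T$, $\sigma_m^2\geq1/(3L)$ and $\phi\ll L^{1/2}T_2^{-n}$.

Conversely, assume these three conditions. The eigenvalues of $A(g_1)$ are then $\sigma_i^2+O(L^{1/2}T_2^{-n})$. The vector $(-T_2^{-n}\xi(g_1),1)$ is proportional to $k^\top(g^\top g)^{-1}ke_n$, and $s^2(g^\top g)^{-1}$ differs from $e_ne_n^\top$ by $\lesssim T^{-2n}$. Hence $|\xi(g_1)|=T_2^n\tan\phi+O(T^{-n})$. Finally, $\upsilon$ changes $A$ by $O(1/(\Lambda L))$ and $\xi$ by $O(L/\Lambda)$. So the integrand vanishes for $\phi>T_2^{-n}$, and otherwise it equals
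$$F(g)W(\sigma^2)\varphi(T_2^n\phi)+O(T^\eta/L).$$
Integrating over the sphere $\{ke_n\}$ gives \eqref{approx}. \qed

\subsection{Proof of Theorem \ref{thm1}}\label{concl}
By Lemma \ref{factor} and Corollary \ref{neutral} we may replace $F$ in \eqref{goal} by $cT_2^{nm}f_1*b$. Put $v=\mathcal R(b)u$. Unfolding gives
$$\KK_{\kappa*f_1*b*\kappa}(z,w)=\int_G\kappa(g)\int_{\Gamma\backslash G}\KK_{f_1}(zg,h)\,v(h)\,dh\,dg.$$
Recall that $\|\kappa\|_1\lesssim1$. Together with \eqref{b} and Corollary \ref{neutral}, this gives $\|v\|_1\lesssim1$ and $\|v\|_2^2\lesssim M$, and hence $\|v\|_{4/3}\lesssim M^{1/4}$. We claim that $f=\KK_{f_1}(z,\cdot)$ satisfies
\begin{equation}\label{key}
\int_{\Gamma\backslash G}\Xi(f(h))\,dh\lesssim1,
\end{equation}
uniformly for $z$ in a compact set. Granting this, we apply H\"older's inequality where $|f|\leq M$ and the Cauchy--Schwarz inequality elsewhere. We get
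$$\int|fv|\lesssim M^{1/2}\|v\|_{4/3}+\|v\|_2\lesssim M^{3/4}.$$
The total contribution is $\lesssim T_2^{nm}M^{3/4}=\Lambda^dM^{-1/4}$. This proves \eqref{goal} once $\eta$ is small in terms of $\omega$.

To prove \eqref{key}, put
$$\upsilon(y)=\begin{pmatrix}S^{1/2}&0\\p^\top S^{1/2}&(\det S)^{-1/2}\end{pmatrix}\qquad(y=(S,p)\in\mathcal Y).$$
By invariance of the measure, it suffices to bound the integral of $\Xi(f(h\upsilon(y)))$ over $h$ and $y$. We have $\tr A(g\upsilon(y))=\langle x(g),y\rangle$. If $\mathcal Y$ is small enough, $f_1(g\upsilon(y))\neq0$ implies $g\in\mathcal D$. Thus
$$f(h\upsilon(y))=\sum_{g\in X_h}a_g(y)\Phi(\ell_{x(g)}(y)),$$
with amplitudes as in Lemma \ref{main}.

Split $X_h$ into the $\lesssim1$ classes of Lemma \ref{space}a), and split each class according to membership in $\mathcal B$. We may treat these sets separately, because $\Xi(t_1+\dots+t_j)\leq j^4\sum\Xi(t_i)$. By the first part of Lemma \ref{main}, the exceptional $h$ of Lemma \ref{space}c) contribute $\lesssim r_0M^2\leq1$. Likewise the points in $\mathcal B$ contribute
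$$\lesssim\frac{M^2}Z\int_{\Gamma\backslash G}|X_h\cap\mathcal B|\,dh=\frac{M^2}Z\vol\mathcal B\lesssim1.$$
All remaining sets satisfy (S1)--(S3), and the second part of Lemma \ref{main} applies. This proves \eqref{key} and Theorem \ref{thm1}. \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $n\geq4$ and fix $w$. We decompose $\KK_{\chi_T}(\cdot,w)\in L^2(\Gamma\backslash G)$ into the constant \eqref{const}, the Epstein part $\mathcal P_T$, and a remainder $\mathcal Q_T$. On the spectrum of the remainder, $\|\Re\mu\|\leq(n-3)/2$.

\emph{The remainder.} By Lemma \ref{l2}, for $T\leq T'<T''\leq2T$ we have
$$\|\mathcal Q_{T''}-\mathcal Q_{T'}\|_2^2\ll T^{n(n-3)+\eps}\vol\{T'<\|g\|\leq T''\},\qquad\|\mathcal Q_T\|_2\ll T^{n(n-2)+\eps}.$$
Let $T$ be a power of $2$, and divide $[T,2T]$ into $T^{nm}$ equal intervals. As in the Rademacher--Menshov inequality, every initial segment is a union of dyadic blocks of different lengths. For each length, the squared norms of the increments sum to $O(T^{2n(n-2)+\eps})$. So the maximum of $|\mathcal Q_{T'}|$ over the division points $T'$ has $L^2$-norm $O(T^{n(n-2)+\eps})$. By the Borel--Cantelli lemma, for almost every $z$ we have $\mathcal Q_{T'}(z)\ll T'^{\,n(n-2)+\eps}$ at all division points.

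\emph{The Epstein part.} Let $\mathcal Z(z,u)$ be the continuation of $\sum_{0\neq v\in\Z^n}|vz|^{-u}$. Its only pole is at $u=n$, and it has a functional equation relating $u$ to $n-u$ and $z$ to $z^{-\top}$ (see \cite{Te}). The convexity bound gives
\begin{equation}\label{cvx}
\mathcal Z(z,n-u)\mathcal Z(w,u)\ll(1+|u|)^{n/2+\eps}\qquad(\eps\leq\Re u\leq n/2).
\end{equation}
Up to a non-zero constant,
$$\mathcal P_T(z)=\int_{(1/2)}\tilde\chi_T(\mu(s))\frac{\mathcal Z(z,n-ns)\mathcal Z(w,ns)}{\zeta(n-ns)\zeta(ns)}\,ds,$$
with $\mu(s)$ as in \eqref{eps}.

We move the contour in \eqref{mellin} to $\Re u=(n-3)/2$, crossing only the pole at $u=s+(n-3)/2$. By Stirling's formula, the gamma quotient on the new line is exponentially small for $|\Im u|\leq|\Im s|/2$, and it is $\ll(1+|u|)^{-nm/4-3/2}$ otherwise. So the shifted integral contributes $\ll T^{n(n-2)}(1+|s|)^{-nm/4-1/2}$ to $\tilde\chi_T(\mu(s))$. This is integrable against \eqref{cvx}, since $n\geq4$. Inserting the residue, we obtain $\mathcal P_T(z)=I(T)+O(T^{n(n-2)})$, where
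$$I(T)=T^{n(n-2)}\int_{(n/2)}T^uH(u)\,du$$
and, for a constant $C\neq0$,
$$H(u)=C\,\frac{\Gamma(\frac{u-1}2)}{\Gamma(\frac{u+n(n-2)}2+1)}\,\frac{\mathcal Z(z,n-u)\mathcal Z(w,u)}{\zeta(n-u)\zeta(u)}.$$

The pole of the gamma factor at $u=1$ is cancelled by $1/\zeta(u)$. So in $0<\Re u\leq n/2$, the function $H$ can have poles only at zeros of $\zeta(u)$. For $\Re u\geq\Theta+\eps$ we have $1/\zeta(u)\ll(1+|u|)^\eps$; if $\Theta<1$, this follows from Littlewood's argument \cite[Section 14.2]{Ti}. Hence $H(u)\ll(1+|u|)^{-3}$ for $\Theta+\eps\leq\Re u\leq n/2$. In particular, $I$ varies by $O(1)$ between consecutive division points, as does $c_nT^{nm}$. By monotonicity of $\mathcal N_n$ we conclude that for almost every $z$ and all $T\geq1$
$$E_n(T;z,w)=I(T)+O(T^{n(n-2)+\eps}).$$
Moving the contour to $\Re u=\Theta+\eps$ gives the upper bound.

\emph{Sharpness.} Suppose that $I(T)\ll T^{n(n-2)+\Theta'}$ with $0<\Theta'<\Theta$. Then
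$$\int_1^\infty I(T)T^{-n(n-2)-u-1}\,dT$$
is holomorphic for $\Re u>\Theta'$. For $\Re u>n/2$ it equals $\int_{(n/2)}H(u')(u-u')^{-1}du'$. Continuing this across the line of integration, we see that $H$ is holomorphic for $\Theta'<\Re u<n/2$. There is a zero $\rho$ of $\zeta$ in this strip, so $\mathcal Z(z,n-\rho)\mathcal Z(w,\rho)=0$.

Both factors are real analytic in the matrix variable, and neither vanishes identically. Indeed, the Chowla--Selberg expansion \cite{Te} gives
$$\mathcal Z({\rm diag}(t,t^{-1/m},\ldots,t^{-1/m}),n-\rho)\sim2\zeta(n-\rho)t^{\rho-n}\qquad(t\to0),$$
and the functional equation handles the second factor. As $\zeta$ has only countably many zeros, the pairs $(z,w)$ in question form a null set. \qed

\end{document}
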